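\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Dtrain}{\mathcal{D}^{\mathrm{train}}}
\newcommand{\Dtest}{\mathcal{D}^{\mathrm{test}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathsf{opt}}
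\newcommand{\tv}{\mathrm{d}_{\mathrm{TV}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\title{Distribution-Free Learning of Halfspaces with Covariate Shift,\\ and of Polytopes, in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study learning under covariate shift when the training distribution and the test distribution are both arbitrary. In \emph{PQ learning} the learner may abstain on individual test points, and in \emph{TDS learning} it may reject the whole test distribution. For halfspaces over $\R^d$, the known algorithms in these models need a well-behaved training distribution, membership queries, or time exponential in $d$.

We give PQ and tolerant TDS learners for halfspaces with error $\eps$ and running time $2^{O(d^{10/11}\log^3(d/\eps))}$, for every pair of distributions. There is no margin assumption, and the dependence on the bit length of the examples is polynomial. Because the exponent is only polylogarithmic in $1/\eps$, the same method PAC learns intersections of $s$ halfspaces, under every distribution, in time $2^{O(d^{10/11}\log^3(ds/\eps))}$. This is subexponential for up to $2^{d^{\Omega(1)}}$ halfspaces. Without a margin, subexponential time was previously known for $O(\log d/\log\log d)$ halfspaces.

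All of these results come from an approximation algorithm for one geometric problem: find a halfspace that contains one given set of points and cuts off as much as possible of another. Its analysis combines a density increment argument, compressed sensing, and a new way of passing over unboundedly many scales of the target halfspace in a single step.
\end{abstract}

\section{Introduction}

A classifier is usually deployed on data that differ from the data it was trained on. If the two distributions are unrelated, no learner can be accurate everywhere, and the most one can ask is that it recognize when its predictions are unsupported. Two models make this precise. In both, the learner receives labeled examples from $\Dtrain$ and unlabeled examples from $\Dtest$.

\medskip\noindent\textbf{PQ learning} \cite{GKKM20,KK21}. The learner outputs a classifier that may abstain. It must rarely abstain on $\Dtrain$, and it must rarely make a wrong prediction on $\Dtest$.

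\medskip\noindent\textbf{Testable learning with distribution shift (TDS)} \cite{KSV24}. The learner either rejects or outputs a classifier that is accurate on $\Dtest$. It must accept when there is no shift. A \emph{tolerant} learner \cite{GSSV24} must also accept when the shift is small in total variation distance.

\medskip
Goel, Shetty, Stavropoulos and Vasilyan \cite{GSSV24} gave the first dimension-efficient PQ and tolerant TDS learners for halfspaces and other classes. Their guarantees hold when the training marginal is Gaussian or uniform on the hypercube, and they ask how far this assumption can be relaxed. It cannot be dropped for free. Distribution-free PQ and TDS learning are both equivalent to reliable agnostic learning \cite{KK21,KPSV26}. For halfspaces, reliable learning implies PAC learning of intersections of halfspaces, for which statistical query algorithms need time $2^{\Omega(\sqrt d)}$ \cite{KS07}. On the other side, to our knowledge no distribution-free algorithm with running time $2^{o(d)}$ was known for PQ, TDS or reliable learning of halfspaces over $\R^d$, or for PAC learning polytopes with polynomially many facets.

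\subsection{Our results}

We give subexponential-time algorithms for all of these problems, with no assumption on either distribution. Table~\ref{table:summary} summarizes the results.

\begin{table}[ht]
\centering
\small
\begin{tabular}{@{}llll@{}}
\toprule
Problem & Assumption & Runtime & Reference\\
\midrule
PQ and tolerant TDS, halfspaces & Gaussian training marginal & $d^{O(\log(1/\eps))}$ & \cite{GSSV24}\\
 & membership queries & polynomial & \cite{KPSV26}\\
 & \textbf{none} & $2^{O(d^{10/11}\log^3(d/\eps))}$ & Thm.~\ref{thm:pq}, Cor.~\ref{cor:tds}\\
\midrule
PAC, intersections of $s$ halfspaces & margin $\varrho$ & $2^{O(\sqrt{d\log(1/\varrho)\log s})}$ & \cite{PV26}\\
 & none & $2^{\sqrt d\,(\log d)^{O(s)}}$ & \cite{APS26}\\
 & \textbf{none} & $2^{O(d^{10/11}\log^3(ds/\eps))}$ & Cor.~\ref{cor:polytopes}\\
\bottomrule
\end{tabular}
\caption{Running times in the realizable setting. Factors polynomial in the bit length of the examples, $1/\eps$, $s$ and $1/\varrho$ are omitted.}
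\label{table:summary}
\end{table}

\paragraph{Application: Learning Polytopes.}
Alman, Patel and Servedio \cite{APS26} recently gave the first $2^{o(d)}$-time algorithm for PAC learning an intersection of two halfspaces. Their bound remains subexponential up to about $\log d/\log\log d$ halfspaces. Patel and Vempala \cite{PV26} handle many halfspaces under a margin assumption, and their bound is subexponential when the margin is $2^{-o(d)}$. A halfspace can have a smaller margin than this even over the hypercube \cite{Has94}. Our algorithm needs no margin, and it is subexponential whenever $s,1/\eps\le 2^{d^{c}}$ for a constant $c<1/33$.

\paragraph{Application: Reliable Agnostic Learning.}
We also learn unions of $s$ halfspaces in the reliable model of \cite{KKM12}, in the same running time and with arbitrary labels (Theorem~\ref{thm:reliable}).

\subsection{Our Techniques}

Each of our problems reduces to the following one. We are given point sets $P$ and $Q$. An unknown linear function $\theta$ is positive on $P$ and negative on a subset $Z$ that contains an $\eps$ fraction of $Q$. We must find some linear function that is positive on $P$ and negative on a $2^{-o(d)}$ fraction of $Q$.

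The Forster transform puts $Q$ in a position where a $1/O(d)$ fraction of the points have a large margin. These points may all lie on the positive side of $\theta$. If we remove them and apply the transform again, the same thing can happen again. The values of $\theta$ may occupy about $d$ widely separated scales above the scale of $Z$, with a $1/d$ fraction of the points at each. Guessing even one bit per scale then costs $2^{d}$. We must get past most of the scales without guessing anything about them.

We repeatedly reweight $Q$ so as to increase the density of $Z$. Let $\Gamma\approx d^{1/11}$. If the first two moments of $Z$ differ noticeably from those of $Q$, a random reweighting increases the density by a factor of about $1+\Gamma/d$. This can happen only about $d/\Gamma$ times. Otherwise we call $Z$ \emph{balanced}, and we peel off the points on which $|\theta|$ is largest, using two tools.

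The first tool passes over any \emph{polynomial} range of scales. A linear function that is almost nonnegative on a balanced set and has mean almost zero has small $L_1$ norm on that set. The set of such functions has Gaussian width $\tilde O(\Gamma)$. So $\theta$ can be recovered to inverse polynomial accuracy by linear programming, from $\tilde O(\Gamma^2)$ guessed random measurements.

The second tool passes over an \emph{unbounded} range of scales. Peeling depletes the variance of the remaining points in some directions. Suppose that at most $k$ directions are depleted. Call a set of points \emph{light} if it carries an $O(1/k)$ fraction of the variance in each of the other directions. We show that all linear functions that are bounded outside a light set lie near a single $k$-dimensional subspace, and that this subspace can be computed without knowing $\theta$. We may therefore remove the entire light part of the top of $\theta$ by guessing one cell of a $k$-dimensional hyperplane arrangement.

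Used together, the two tools remove a set that is not light, at a cost of $\tilde O(\Gamma^2)$ guessed bits. The removed points lie almost entirely outside $Z$. So in a direction where they carry variance, either $Z$ has too little variance or $Z$ is overrepresented among the remaining points. Balance limits how often the first case occurs. The second case increases the density by a factor $1+\Omega(\Gamma^{-2})$. Altogether we guess $\tilde O(d/\Gamma+\Gamma^{10})$ bits.

\subsection{Related work}

\noindent\textbf{PQ and TDS Learning.}
Goldwasser, Kalai, Kalai and Montasser \cite{GKKM20} defined PQ learning and solved it with an oracle for empirical risk minimization. Our PQ learner is their Rejectron algorithm, with the oracle replaced by our approximation algorithm. Under distributional assumptions, the algorithms of \cite{KSV24,GSSV24,CGKSV26} rest on sandwiching polynomials, and \cite{DIKM26} proves statistical query lower bounds for Gaussian marginals. Klivans, Patel, Stavropoulos and Vasilyan \cite{KPSV26} prove that distribution-free TDS and PQ learning are equivalent, and they PQ learn halfspaces with membership queries.

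\medskip\noindent\textbf{Reliable Learning.}
The model is due to Kalai, Kanade and Mansour \cite{KKM12}. Kanade and Thaler \cite{KT14} reliably learn majorities over the hypercube in time $2^{\tilde O(\sqrt d)}$ using one-sided polynomial approximation. Their approach depends on the weights being small.

\medskip\noindent\textbf{Origins of the Tools.}
We take from \cite{APS26} the idea of following a Forster transform \cite{For02,DKT21,DTK23} with a randomly guessed region. Density increments for low-rank structure are familiar from work on the log-rank conjecture \cite{Lov16}. The analysis of convex recovery through Gaussian width is due to \cite{Gor88,RV08,CRPW12}. Our subspace is found by determinant-increasing exchanges, as in optimal design \cite{Fed72} and barycentric spanners \cite{AK08}. Tracking the second moments of the points that survive a filter is the basic idea of spectral outlier removal \cite{DKS18,GSSV24}.

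\section{Preliminaries}

\noindent\textbf{Notation.}
We identify a vector $a$ with the linear function $a(x)=a\cdot x$, and we write $t_-=\max(-t,0)$ and $t_+=\max(t,0)$. The norm $\|\cdot\|$ is the Euclidean norm on vectors and the operator norm on matrices, and $\|\cdot\|_F$ is the Frobenius norm. Sets of points are multisets. Given an ambient multiset $X$, we write $\E$ for the average over $X$ and $\E_Z$ for the average over a subset $Z$. The \emph{density} of $Z$ is $|Z|/|X|$. To \emph{guess} an item from a finite list means to choose it uniformly at random.

\medskip\noindent\textbf{Learning Setting.}
A halfspace is a function $x\mapsto\sign(w\cdot\bar x)$, where $\bar x=(x,1)$ and $\sign(0)=1$. On a finite sample we may perturb $w$ so that no label changes and no point lies on the boundary. Examples have rational coordinates, and $b$ denotes the largest bit length of an example that is drawn. Throughout, $\eps,\delta\in(0,1/2]$.

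\medskip\noindent\textbf{Properties of Point Sets.}
The next definition is used for points in $\R^n$, where $n\le d$.

\begin{definition}\label{def:balanced}
A multiset $X$ is \emph{$\alpha$-isotropic} if $\|x\|^2\le 2d$ for all $x\in X$ and $\|\E[xx^\top]-I\|\le\alpha$. A nonempty subset $Z\subseteq X$ is \emph{$t$-balanced} if
\[
\|\E_Z[x]-\E[x]\|\le t/\sqrt d
\qquad\text{and}\qquad
\|\E_Z[xx^\top]-\E[xx^\top]\|_F\le t .
\]
\end{definition}

\section{Cutting Procedure}\label{sec:cutting}

Fix a finite set $P\subseteq\mathbb{Q}^d$ and a finite multiset $Q\subseteq\mathbb{Q}^d\setminus\{0\}$. A vector $w$ is \emph{valid} if $w\cdot x>0$ for every $x\in P$. It \emph{cuts} a point $x\in Q$ if $w\cdot x<0$.

\begin{theorem}[Cutting Procedure, see Appendix~\ref{app:cutting}]\label{thm:main}
There is an absolute constant $C$ such that the following holds with
\[
K=K(d,\eps)=C\,d^{10/11}\log^3(d/\eps).
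\]
A randomized algorithm, given $P$, $Q$, $\eps$ and $\delta$, runs in time $2^{K}\cdot\poly(\text{input length})\cdot\log(1/\delta)$ and either fails or outputs a valid vector. If some valid vector cuts at least $\eps|Q|$ points, then with probability at least $1-\delta$ the output is a valid vector that cuts at least $2^{-K}|Q|$ points.
\end{theorem}

The ratio $2^{-K}$ does not depend on $|P|$, on $|Q|$ or on the bit length. This is what permits learning, since the samples can be taken much larger than $2^K$.

The algorithm repeats Algorithm~\ref{alg:trial} many times and keeps the best output. We pad the points with zeros so that $d$ exceeds a large absolute constant, and we fix
\begin{equation}\label{eq:params}
\Gamma=\lceil d^{1/11}\rceil,\qquad k=5\Gamma^2,\qquad \tau=\frac{1}{10^4k},\qquad N=\Bigl\lfloor \frac{4\Gamma^2}{\tau^2}\Bigr\rfloor+2,\qquad \zeta=d^{-7}.
\end{equation}
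Then $\tau=\Theta(d^{-2/11})$ and $N=O(\Gamma^6)\le d$. The remaining parameters, $K_0=O(d^{10/11}\log^3(d/\eps))$, $m=\poly(d/\eps)$ and $T_1,T_2$, are set in Appendix~\ref{app:final}.

\begin{algorithm}[ht]
\caption{One trial of the cutting procedure}\label{alg:trial}
\KwIn{$P$, $Q$, $\eps$}
Let $Q'$ consist of $2^{2K_0}$ copies of each element of $Q$\;
\For{at most $T_1+T_2$ rounds}{
Split $Q'$ into pieces by repeated Forster transforms. Guess a piece, and let $\bar X$ be its isotropic image\;
Guess whether the round is short or long\;
\eIf{the round is short}{
Obtain a weight function $\psi:\bar X\to[0,1]$ from Lemma~\ref{lem:short}\;
}{
Run Algorithm~\ref{alg:long} on a sample $X$ of $m$ points from $\bar X$\;
If it finds a valid vector, \Return that vector. Otherwise it gives a weight function $\psi$\;
}
Replace $Q'$ by the chosen piece, with each multiplicity multiplied by $\psi$ and rounded down\;
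}
\end{algorithm}

\noindent\textbf{Proof overview.}
Let $Z$ be the set cut by the unknown valid vector. We follow one sequence of correct guesses. When $Z$ is unbalanced we take a short round. It succeeds with inverse polynomial probability and multiplies the density of $Z$ by $1+\tilde\Omega(\Gamma/d)$. When $Z$ is balanced we take a long round. It has at most $N=O(\Gamma^6)$ epochs, each of which guesses $\tilde O(\Gamma^2)$ bits. It either finds the required vector or multiplies the density by $1+\Omega(\tau)$. The density never exceeds $1$, so there are $\tilde O(d/\Gamma)$ short rounds and $\tilde O(\Gamma^2)$ long rounds. Each round shrinks $Q'$ by at most a polynomial factor.

\medskip\noindent\textbf{Comparison with \cite{APS26}.}
The procedure of \cite{APS26} finds a large region on which a halfspace is nearly constant. The value of the constant is decided by the side on which the large-margin points happen to lie. We need to reach a \emph{prescribed} side, even if its points have a far smaller margin than all others. This is why one facet at a time suffices for us, and why the number of facets enters only through $\log s$.

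\section{Selective Classification with Arbitrary Training Distributions}

\begin{definition}[Distribution-Free PQ Learning \cite{GKKM20}]
Let $\Dtrain$ and $\Dtest$ be arbitrary distributions on $\R^d$, and let $f^*$ be an unknown concept from the class. The learner receives samples from $\Dtrain$ labeled by $f^*$ and unlabeled samples from $\Dtest$. With probability at least $1-\delta$ it must output a hypothesis $h:\R^d\to\{\pm1\}$ and a selector $g:\R^d\to\{0,1\}$ such that:
\begin{enumerate}[label=(\alph*),nosep]
\item (\emph{accuracy}) $\pr_{x\sim\Dtest}[h(x)\ne f^*(x)\text{ and }g(x)=1]\le\eps$;
\item (\emph{rejection rate}) $\pr_{x\sim\Dtrain}[g(x)=0]\le\eps$.
\end{enumerate}
\end{definition}

\subsection{PQ Learning of Halfspaces}

\begin{theorem}[PQ Learning of Halfspaces]\label{thm:pq}
Halfspaces over $\R^d$ can be PQ learned, for all training and test distributions, in time $2^{O(d^{10/11}\log^3(d/\eps))}\cdot\poly(b,\log(1/\delta))$.
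\end{theorem}

\begin{proof}
Let $K=K(d+1,\eps/2)$ and $J=\lceil 2^K\ln(2/\eps)\rceil$. Draw $M$ training examples and $M$ test examples, where $M=\poly(d,J,1/\eps)\log(1/\delta)$. Let $P=\{y\bar x\}$, where $(x,y)$ ranges over the training examples. Find a valid $w_0$ by linear programming, and put $h(x)=\sign(w_0\cdot\bar x)$.

Initially every test example is active. While more than $\eps M/2$ are active, apply Theorem~\ref{thm:main} to $P$ and
\[
Q=\{h(x)\bar x: x\text{ is active}\},
\]
with parameter $\eps/2$ and failure probability $\delta/(2J)$. If the output $w$ cuts at least $2^{-K}|Q|$ points, record it and deactivate every $x$ with $\sign(w\cdot\bar x)\ne h(x)$. Otherwise stop. Every cut point is deactivated, so there are at most $J$ calls. Let $g(x)=1$ if every recorded halfspace agrees with $h$ at $x$, and let $g(x)=0$ otherwise.

Suppose that no call fails. Then at the end $h$ errs on at most $\eps M/2$ active examples. Otherwise the weight vector of $f^*$ would be valid and would cut an $\eps/2$ fraction of $Q$, and we would not have stopped. All recorded vectors are valid, so $g=1$ on every training example. The events $\{g=0\}$ and $\{g=1,\ h\ne f^*\}$ are fixed Boolean combinations of at most $J+2$ halfspaces. By Fact~\ref{fact:vc}, with probability at least $1-\delta/2$ their true probabilities are within $\eps/2$ of their empirical ones.
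\end{proof}

\subsection{Reliable Learning and Polytopes}

Let $\D$ be any distribution on $\R^d\times\{\pm1\}$. The false positive and false negative rates of $h$ are
\[
\mathrm{FP}(h)=\pr_{\D}[h(x)=1,\ y=-1],\qquad \mathrm{FN}(h)=\pr_{\D}[h(x)=-1,\ y=1].
\]
Let $\opt_s$ be the infimum of $\mathrm{FN}(f)$ over all unions $f$ of at most $s$ open or closed halfspaces with $\mathrm{FP}(f)=0$.

\begin{theorem}[Reliable Learning]\label{thm:reliable}
Given samples from any $\D$, an algorithm running in time $2^{O(d^{10/11}\log^3(ds/\eps))}\cdot\poly(b,\log(1/\delta))$ outputs, with probability at least $1-\delta$, a union of halfspaces $h$ with $\mathrm{FP}(h)\le\eps$ and $\mathrm{FN}(h)\le\opt_s+\eps$.
\end{theorem}

\begin{proof}
Let $K=K(d+1,\eps/(2s))$ and $J=\lceil 2^K\ln(2/\eps)\rceil$. Draw $M=\poly(d,J,1/\eps)\log(1/\delta)$ examples. Let $P$ consist of the points $\bar x$ with label $-1$, and let $Q$ consist of those with label $1$. While $|Q|>\eps M/2$, apply Theorem~\ref{thm:main} with parameter $\eps/(2s)$ and failure probability $\delta/(2J)$. If the output $w$ cuts at least $2^{-K}|Q|$ points, add the halfspace $\{w\cdot\bar x<0\}$ to $h$ and delete the cut points from $Q$. Otherwise stop. There are at most $J$ calls.

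Fix a union $f$ of at most $s$ halfspaces with $\mathrm{FP}(f)=0$ and $\mathrm{FN}(f)\le\opt_s+\eps/6$. Almost surely it contains no negative example. Suppose that no call fails. At the end $f$ contains at most $\eps M/2$ points of $Q$, since otherwise one of its halfspaces would give a valid vector that cuts an $\eps/(2s)$ fraction of $Q$. So on the sample, $h$ has no false positives and at most $\eps M/2$ more false negatives than $f$. By Fact~\ref{fact:vc} and Hoeffding's inequality, with probability at least $1-\delta/2$ the empirical rates of $h$ and $f$ are within $\eps/6$ of the true rates.
\end{proof}

The complement of an intersection of $s$ halfspaces is a union of $s$ halfspaces. For the negated labels we therefore have $\opt_s=0$, and Theorem~\ref{thm:reliable} with $\eps/2$ in place of $\eps$ gives the following.

\begin{corollary}[PAC Learning of Polytopes]\label{cor:polytopes}
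Intersections of $s$ halfspaces over $\R^d$ can be PAC learned to error $\eps$, under every distribution, in time $2^{O(d^{10/11}\log^3(ds/\eps))}\cdot\poly(b,\log(1/\delta))$. The hypothesis is an intersection of halfspaces.
\end{corollary}

\section{Tolerant TDS Learning}

A TDS learner with tolerance $\eta$ receives the same samples as a PQ learner. It either rejects, or accepts and outputs a hypothesis. With probability at least $1-\delta$, it must accept if $\tv(\Dtrain,\Dtest)\le\eta$, and any hypothesis it outputs must meet the stated error bound on $\Dtest$. We use the reduction of \cite{KSV24,GSSV24}.

\begin{corollary}[Tolerant TDS Learning of Halfspaces]\label{cor:tds}
For every $\eta\in[0,1)$, halfspaces over $\R^d$ have a distribution-free TDS learner with tolerance $\eta$, error $\eta+\eps$, and the running time of Theorem~\ref{thm:pq}.
\end{corollary}

\begin{proof}
Run Theorem~\ref{thm:pq} with parameters $\eps/4$ and $\delta/2$. Use fresh samples to estimate $p=\pr_{\Dtest}[g=0]$ to within $\eps/4$. Accept and output $h$ if the estimate is at most $\eta+\eps/2$. If the distributions are $\eta$-close, then $p\le\eta+\eps/4$ and we accept. If we accept, then $p\le\eta+3\eps/4$, and the error of $h$ is at most $p+\eps/4$.
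\end{proof}

\noindent\textbf{Limitations and Future Work.}
We do not reach the exponent $1/2$ of the lower bound in \cite{KS07}, and we do not expect $10/11$ to be optimal. Our PQ and TDS guarantees are for the realizable setting, because the cutting procedure treats $P$ as a set of hard constraints. The constants are large, and the algorithms are of theoretical interest only. PQ learning of polytopes with polynomially many facets does not follow from our method, since it would require finding a region inside all of the halfspaces at once.

\appendix

\section{Extended Preliminaries}

\subsection{Results we use}

\begin{fact}[Forster Transform, {\cite[Proposition 7.1]{DTK23}}]\label{fact:forster}
Given a multiset of nonzero rational vectors in $\R^d$ and $\alpha>0$, a randomized algorithm runs in time polynomial in the input length and $1/\alpha$. With high probability it returns a subspace $V$ of dimension $n\ge1$ and a linear map $A:V\to\R^n$ with the following properties. At least an $n/d$ fraction of the vectors lie in $V$. The average of $(Aq)(Aq)^\top/\|Aq\|^2$ over these vectors $q$ has all its eigenvalues in $[(1-\alpha)/n,(1+\alpha)/n]$.
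\end{fact}

These properties can be checked, so the algorithm can be repeated until they hold.

\begin{fact}[{\cite{Gor88}}]\label{fact:gordon}
Let $T$ be a set of unit vectors in $\R^n$ whose Gaussian width $\E_{a\sim\mathcal N(0,I)}\sup_{u\in T}a\cdot u$ is at most $w$. Let $G\in\R^{\ell\times n}$ have independent $\mathcal N(0,1/\ell)$ entries, where $\ell\ge C(w^2+1)$ for a large absolute constant $C$. With probability at least $0.9$, we have $\|Gu\|\ge 1/2$ for all $u\in T$.
\end{fact}

\begin{fact}[Uniform Convergence, see \cite{AB99}]\label{fact:vc}
Consider a class of $[0,1]$-valued functions whose subgraphs have VC dimension $v$. With probability at least $1-\delta$, a sample of size $O((v\log(1/\xi)+\log(1/\delta))/\xi^2)$ estimates all of their means to within $\xi$. A fixed Boolean combination of $J$ sets, each from a class of VC dimension $v$, ranges over a class of VC dimension $O(vJ\log(2J))$.
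\end{fact}

\begin{fact}[see {\cite[Chapter 9]{OD14}}]\label{fact:hyper}
A polynomial $\Xi$ of degree at most $2$ in independent Gaussians satisfies $\E\,\Xi^4\le81(\E\,\Xi^2)^2$. Hence $\pr[\Xi^2\ge\frac14\E\,\Xi^2]\ge1/144$, by the Paley--Zygmund inequality.
\end{fact}

\subsection{Numerical precision}

Linear programs with rational data, including those with strict inequalities, are solved exactly in polynomial time \cite{GLS88}. Gaussian variables, eigenvectors and square roots are used only in inequalities with slack at least $1/\poly(m)$, where $m$ is the sample size in Algorithm~\ref{alg:trial}. They can be replaced by rational approximations. In particular, the only properties required of the subspace $U$ below are \eqref{eq:U}, and every subspace defined from $U$ is computed from it exactly. Bit lengths do not accumulate between rounds, since each round starts from the original points with integer multiplicities.

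\section{Additional Tools}

\subsection{Random reweighting}

\begin{lemma}[Short Round]\label{lem:short}
Let $\bar X$ be a multiset with $\|x\|^2\le2d$ for all $x\in\bar X$, and let $Z\subseteq\bar X$ be nonempty and not $(\Gamma/2)$-balanced. A polynomial-time procedure that does not see $Z$ outputs, with probability at least $1/800$, a function $\psi:\bar X\to[1/3,1]$ with
\[
\E_Z[\psi]\ge\Bigl(1+\frac{\Gamma}{1500\,d\ln d}\Bigr)\E[\psi].
\]
\end{lemma}

\begin{proof}
Let $T^2=100\,d\ln d$ and $a\sim\mathcal N(0,I)$. Guess one of the two functions $p(x)=a(x)/T$ and $p(x)=a(x)^2/T^2$, and let $q$ be $p$ clipped to $[-1,1]$. Guess a sign and output $\psi=(2\pm q)/3$.

Put $\Xi=\E_Z[p]-\E[p]$, which is a polynomial in $a$. Let $\mu$ and $\Delta$ be the differences of the first and second moments in Definition~\ref{def:balanced}. For the linear choice of $p$ we have $\E_a\Xi^2=\|\mu\|^2/T^2$, and for the quadratic choice we have $\E_a\Xi^2\ge\|\Delta\|_F^2/T^4$. Since $Z$ is not balanced and $T^2\ge d$, one of the two choices has $\E_a\Xi^2\ge\Gamma^2/(4T^4)$. For that choice, Fact~\ref{fact:hyper} gives $|\Xi|\ge\Gamma/(4T^2)$ with probability at least $1/144$.

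For both choices, $|p(x)-q(x)|\le (a(x)/T)^2\,\one[|a(x)|>T]$. The variable $a(x)/T$ is Gaussian with variance at most $1/(50\ln d)$, so this bound has expectation at most $d^{-12}$. By Markov's inequality, $\E_Z|p-q|+\E|p-q|\le d^{-2}$ except with probability $2d^{-10}$. So $|\E_Z[q]-\E[q]|\ge\Gamma/(5T^2)$ with probability at least $1/200$. With the correct sign, $\E_Z[\psi]/\E[\psi]\ge1+\Gamma/(15T^2)$. The two guesses cost a factor of $4$.
\end{proof}

\subsection{Jumping over light levels}

For the rest of this appendix, $X\subseteq\R^n$ is a $(1/d)$-isotropic multiset of $m\ge d/\eps$ rational points. For $S\subseteq X$ we write
\[
\Sigma_S=\E[xx^\top\one_S],\qquad \langle a,a'\rangle_S=a^\top\Sigma_Sa',\qquad \|a\|_S^2=\langle a,a\rangle_S .
\]
More generally, for $r:S\to[0,1]$ we write $\langle a,a'\rangle_r=\E[r(x)a(x)a'(x)\one_S]$, with seminorm $\|\cdot\|_r$. We work with a subspace $U\subseteq\R^n$ such that
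\begin{equation}\label{eq:U}
\operatorname{codim}U\le k\qquad\text{and}\qquad \|u\|_S^2\ge\|u\|^2/3\quad\text{for all }u\in U .
\end{equation}
A function $r$ is \emph{$t$-light} if $\|u\|_r^2\le t\|u\|^2$ for all $u\in U$. A subset of $S$ is \emph{light} if its indicator function is $\tau$-light.

We first record a net whose size does not depend on the scales of the linear forms involved.

\begin{lemma}\label{lem:net}
Let $F$ be a family of $M$ linear forms on a space $Y$ of dimension at most $k$, and let $t\ge1$ be an integer. One can list at most $(M(2t+1))^k$ vectors of $Y$ with the following property. Suppose that $F'\subseteq F$ spans the dual of $Y$, and that $|l(y)|\le1$ for all $l\in F'$. Then some listed $y'$ has $|l(y-y')|\le k/t$ for all $l\in F'$.
\end{lemma}

\begin{proof}
For each basis of the dual contained in $F$, list the vectors on which every form in the basis takes a value in $[-1,1]\cap\frac1t\mathbb Z$. Given $F'$, take a basis in $F'$ whose determinant is largest in absolute value. By Cramer's rule, every form in $F'$ is a combination of this basis with coefficients in $[-1,1]$. Round the values of $y$ on this basis.
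\end{proof}

\begin{lemma}[A Common Subspace]\label{lem:subspace}
Given $S$, a subspace $U$ satisfying \eqref{eq:U}, and an integer $B\ge1$, one can compute in time $m^{O(k)}\poly(B,\text{input length})$ a subspace $Y$ of dimension at most $k$ with the following property. Every $\theta$ with $\|\theta\|\le2^B$ for which $\{x\in S:|\theta(x)|>1\}$ is light lies within Euclidean distance $24$ of $Y$.
\end{lemma}

\begin{proof}
Let $\kappa=4^{-B}$. For $r:S\to[0,1]$, define a norm $\res(\cdot,r)$ by
\[
\res(a,r)^2=\|a\|_{1-r}^2+\kappa\|a\|^2 .
\]
We maintain $2k$ pairs $(a_i,r_i)$ such that $r_i$ is $2\tau$-light and $\res(a_i,r_i)\le1$. Let $\pi$ be the orthogonal projection onto $U^\perp$, and let $H=\sum_i\pi(a_i)\pi(a_i)^\top$, viewed as an operator on $U^\perp$. Initially $r_i=0$ for all $i$, and the $a_i$ are an orthogonal basis of $U^\perp$ with norms in $[1/4,1/2]$, padded with zero vectors. Thus $\det H\ge16^{-k}$ at the start. Since $\kappa\|a_i\|^2\le1$, we always have $\det H\le(2k/\kappa)^k$.

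Given the current pairs, put $\omega=(1-\sum_ir_i)_+$ and
\[
\langle a,a'\rangle_*=\langle a,a'\rangle_\omega+\kappa\,a\cdot a' .
\]
Since $\omega\le1-r_i$, we have $\|a_i\|_*\le1$. Since $1-\omega\le\sum_ir_i$ is $4k\tau$-light and $4k\tau\le1/12$, condition \eqref{eq:U} gives
\begin{equation}\label{eq:star}
\|u\|\le2\|u\|_*\qquad\text{for all }u\in U .
\end{equation}
Let $Y$ be the orthogonal complement of $U$ with respect to $\langle\cdot,\cdot\rangle_*$. Call a pair $(y',r')$ \emph{improving} if $y'\in Y$, $\|y'\|_*\ge3\sqrt k$, the function $r'$ is $2\tau$-light, and $\res(y',r')\le1$.

\medskip\noindent\emph{An improving pair doubles the determinant.}
Let $\beta=\pi(y')^\top H^{-1}\pi(y')$. Then $\pi(y')=\sum_ic_i\pi(a_i)$ for coefficients with $\sum_ic_i^2=\beta$. The vector $y'$ has the smallest $*$-norm in its coset modulo $U$, so
\[
3\sqrt k\le\|y'\|_*\le\Bigl\|\sum_ic_ia_i\Bigr\|_*\le\sum_i|c_i|\le\sqrt{2k\beta}.
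\]
Adding the pair $(y',r')$ therefore multiplies $\det H$ by $1+\beta>4$. For the enlarged matrix $H'$, the $2k+1$ leverage scores $\pi(a)^\top H'^{-1}\pi(a)$ sum to $\dim U^\perp\le k$. One of them is below $1/2$, and deleting that pair decreases the determinant by a factor of at most $2$. So there can be only $O(k(B+\log k))$ such exchanges.

\medskip\noindent\emph{The search.}
Apply Lemma~\ref{lem:net} with $t=m^4$ to the restrictions to $Y$ of the following forms, each divided by $4\sqrt k$:
\[
x/\sqrt m\quad(x\in S),\qquad \sqrt{\omega(x)/m}\;x\quad(x\in S),\qquad \sqrt\kappa\,e_j\quad(j\le n).
\]
There are at most $3m$ forms. For each listed $y'$ with $\|y'\|_*\ge3\sqrt k$, look for an $r'$ that makes $(y',r')$ improving. This is a semidefinite feasibility problem in $r'$. The ellipsoid method solves it in polynomial time whenever there is a $\tau$-light $r$ with $\res(y',r)\le11/12$, because both constraints then have slack \cite{GLS88}. The slack also lets us round $r'$ to a fixed polynomial number of bits. The list depends on the current pairs only through $\omega$, so bit lengths do not grow between exchanges. If an improving pair is found, make the exchange and repeat. Otherwise output $Y$.

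\medskip\noindent\emph{Correctness.}
Let $\theta$ be as in the statement. Put $a=\theta/2$, and let $r$ be the indicator of $\{x\in S:|\theta(x)|>1\}$. Then $r$ is $\tau$-light and $\res(a,r)\le1$. Write $a=y+u$ with $y\in Y$ and $u\in U$. By Cauchy--Schwarz and \eqref{eq:star},
\begin{align*}
\|u\|_*^2=\langle a,u\rangle_*
&=\bigl(\langle a,u\rangle_{\omega(1-r)}+\kappa\,a\cdot u\bigr)+\langle a,u\rangle_{\omega r}\\
&\le\res(a,r)\,\|u\|_*+\|a\|_*\sqrt\tau\,\|u\|
\;\le\;\bigl(1+2\sqrt\tau\,\|a\|_*\bigr)\|u\|_* .
\end{align*}
Now $\|a\|_*\le\|y\|_*+\|u\|_*$ and $2\sqrt\tau\le1/2$. Hence $\|u\|_*\le2+4\sqrt\tau\|y\|_*$, and
\[
\|u\|\le4+8\sqrt\tau\,\|y\|_* .
\]
If $\sqrt\tau\|y\|_*\le1$, then $\|u\|\le12$ and $\theta$ is within distance $24$ of $Y$, as required.

Suppose instead that $\sqrt\tau\|y\|_*>1$. We show that the search finds an improving pair. We have $\|u\|\le12\sqrt\tau\|y\|_*$. Isotropy gives $\res(u,r)\le2\|u\|$, so
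\[
\res(y,r)\le\res(a,r)+\res(u,r)\le25\sqrt\tau\,\|y\|_* .
\]
The vector $y_0=y/(30\sqrt\tau\|y\|_*)$ therefore satisfies $\res(y_0,r)\le5/6$ and $\|y_0\|_*=\frac{10}3\sqrt k$. Let $F'$ consist of all the forms above except those of the first kind with $r(x)=1$. It spans the dual of $Y$, because it contains the forms of the third kind. Every form in $F'$ has absolute value at most $1$ on $y_0$. So Lemma~\ref{lem:net} gives a listed $y'$ for which both $\res(y'-y_0,r)$ and $\|y'-y_0\|_*$ are at most
\[
\sqrt{3m}\cdot4\sqrt k\cdot k/m^4\le1/12 .
\]
Then $\|y'\|_*\ge3\sqrt k$ and $\res(y',r)\le11/12$. The search succeeds for this $y'$, which contradicts termination.
\end{proof}

Put $L=34\lceil\sqrt d\rceil$ and $\Lambda=2L+1$. For a vector $y$, define
\[
S^\pm(y)=\{x\in S:\pm y(x)>L+1\}.
\]

\begin{lemma}[Jump]\label{lem:jump}
In the setting and time of Lemma~\ref{lem:subspace}, one can list $m^{O(k)}$ vectors such that the following holds. For every $\theta$ as in that lemma, some listed $y$ has $\theta>1$ on $S^+(y)$, $\theta<-1$ on $S^-(y)$, and $|\theta|\le\Lambda$ on the rest of $S$.
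\end{lemma}

\begin{proof}
A vector $y\in Y$ with $\|y-\theta\|\le24$ has $|y(x)-\theta(x)|\le24\sqrt{2d}\le L$ on $X$, so it has the three properties. These properties depend only on the sets $S^\pm(y)$. The sets in turn depend only on the face containing $y$ in the arrangement of the at most $2m$ hyperplanes $\{y\in Y:y(x)=\pm(L+1)\}$. There are $m^{O(k)}$ faces. We list a point in each by inserting the hyperplanes one at a time and solving linear programs.
\end{proof}

\subsection{Refining by linear programming}

Let $\V\subseteq\R^n$ be a convex cone, given as a linear image of the solution set of a system of strict linear inequalities. Fix $\theta\in\V$, and suppose that
\begin{equation}\label{eq:Z}
Z=\{x\in X:\theta(x)<0\}\quad\text{is $\Gamma$-balanced and has density }\rho\ge\eps/4 .
\end{equation}
Put $\gamma=\Gamma/\sqrt d$ and $T_0=\{u:\|u\|=1,\ \E_Z|u(x)|\le19\gamma\}$. Call a matrix $G$ \emph{good} if $\|G\|_F^2\le10d$ and $\|Gu\|\ge1/2$ for all $u\in T_0$.

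\begin{lemma}\label{lem:width}
For a suitable $\ell=O(\Gamma^2\log m)$, an $\ell\times n$ matrix with independent $\mathcal N(0,1/\ell)$ entries is good with probability at least $0.8$.
\end{lemma}

\begin{proof}
Let $\Phi=\E_Z[xx^\top]$. Balance and isotropy give $\|I-\Phi\|_F\le\Gamma+1$. For $u\in T_0$ and any vector $a$,
\[
a\cdot u=\E_Z[a(x)u(x)]+a^\top(I-\Phi)u\le19\gamma\max_{x\in X}|a(x)|+\|(I-\Phi)a\| .
\]
For a standard Gaussian $a$, the right side has expectation at most $19\gamma\sqrt{2d}\sqrt{2\ln(2m)}+\Gamma+1$. So $T_0$ has Gaussian width $O(\Gamma\sqrt{\log m})$, and Fact~\ref{fact:gordon} applies. The bound on $\|G\|_F$ holds with probability at least $0.9$ by Markov's inequality.
\end{proof}

\begin{lemma}[Refine]\label{lem:refine}
Assume \eqref{eq:U} and \eqref{eq:Z}, and let $G$ be good. Suppose that $|\theta|\le1$ on $S$ and that $|Z\setminus S|\le2d^{-4}|Z|$. Without knowing $\theta$, one can list $m^{O(k+\ell)}$ vectors of $\V$, in polynomial time per vector, one of which, $\varphi$, satisfies one of the following.
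\begin{enumerate}[label=\textnormal{(\alph*)},nosep]
\item $\varphi$ is negative on at least a $\rho\zeta$ fraction of $X$.
\item $|\varphi-\theta|\le4d\zeta$ on $S$, and $\E_Z[|\theta|\one_S]\le8\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W=\{a:\langle a,u\rangle_S=0\text{ for all }u\in U\}$. By \eqref{eq:U} we have $\R^n=U\oplus W$ and $\dim W\le k$. Write $a=a_U+a_W$ for this decomposition. Since $\|\theta\|_S\le1$, we have $\|\theta_W\|_S\le1$ and $\|\theta_U\|\le\sqrt3$. Let $z=\E[x]$ and $\nu=\E[\theta_-\one_S]$.

We enumerate tuples $(\tilde w,c,c_0,\tilde\nu)\in W\times\R^\ell\times\R\times\R$. For each tuple we list a solution $\varphi\in\V$ of the following linear program, if there is one:
\begin{gather*}
|\varphi(x)|\le1\quad\text{and}\quad|\varphi_W(x)-\tilde w(x)|\le\zeta/2\quad\text{for all }x\in S,\\
\|G\varphi_U-c\|_\infty\le\zeta/(2\ell),\qquad|\varphi_U\cdot z-c_0|\le\zeta/2,\qquad\E[\varphi_-\one_S]\le\tilde\nu .
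\end{gather*}
The vector $\tilde w$ ranges over a $\zeta/(2\sqrt m)$-net of the unit ball of the seminorm $\|\cdot\|_S$ on $W$. This is fine enough because $|a(x)|\le\sqrt m\|a\|_S$ for $x\in S$. The quantities $G\theta_U$, $\theta_U\cdot z$ and $\nu$ are bounded by $\poly(d)$, so $c$, $c_0$ and $\tilde\nu$ can range over grids with $\poly(m)$ values per coordinate. Among these $m^{O(k+\ell)}$ tuples there is one for which $\theta$ is feasible and $\tilde\nu\le\nu+\rho\zeta$. Let $\varphi$ be the solution listed for this tuple, and put $u=\varphi_U-\theta_U$. Then
\begin{equation}\label{eq:close}
|\varphi-\theta-u|\le\zeta\ \text{ on }S,\qquad\|Gu\|\le\zeta,\qquad|u\cdot z|\le\zeta .
\end{equation}

Let $\sigma=\nu/\rho=\E_Z[|\theta|\one_S]$. On $Z\cap S$ we have $\theta<0$, so \eqref{eq:close} gives $u\ge\varphi-\zeta$ there. Hence
\[
\E_Z[u_-\one_S]\le\tilde\nu/\rho+\zeta\le\sigma+2\zeta .
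\]
The bound on $|Z\setminus S|$ and the balance of $Z$ give, respectively,
\begin{equation}\label{eq:two}
\E_Z[|u|\one_{X\setminus S}]\le2d^{-4}\sqrt{2d}\,\|u\|\le\gamma\|u\|,\qquad\E_Z[u]\le\zeta+\gamma\|u\| .
\end{equation}
With $\beta=\sigma+3\zeta$, we obtain
\[
\E_Z|u|=\E_Z[u]+2\E_Z[u_-]\le3\gamma\|u\|+2\beta .
\]
We claim that $\gamma\|u\|\le\beta/8$. If not, then $\E_Z|u|\le19\gamma\|u\|$, so $u/\|u\|\in T_0$ and $\|u\|\le2\|Gu\|\le2\zeta$. But then $\gamma\|u\|\le2\gamma\zeta\le\beta/8$, a contradiction.

\medskip\noindent\emph{Case $\sigma\ge8\zeta$.} By \eqref{eq:close} and \eqref{eq:two},
\[
\E_Z[\varphi\one_S]\le-\sigma+\E_Z[u\one_S]+\zeta\le-\sigma+2\zeta+2\gamma\|u\|\le-\tfrac34\sigma+3\zeta\le-3\zeta .
\]
Since $|\varphi|\le1$ on $S$, the function $\varphi$ is negative on at least a $3\zeta$ fraction of $Z$. This gives (a).

\medskip\noindent\emph{Case $\sigma<8\zeta$.} Here $\|u\|\le11\zeta/(8\gamma)\le2\zeta\sqrt d$. By \eqref{eq:close}, $|\varphi-\theta|\le\sqrt{2d}\|u\|+\zeta\le4d\zeta$ on $S$. This gives (b).
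\end{proof}

\section{Cutting Procedure, Omitted Details}\label{app:cutting}

\subsection{The long round}

Let $\Psi$ be the class of functions $x\mapsto v(x)^2\one[x\in\Omega]/(2d)$, where $\|v\|\le1$ and $\Omega$ is an intersection of at most $4N$ open or closed halfspaces. These functions take values in $[0,1]$ on the ball $\|x\|^2\le2d$.

Algorithm~\ref{alg:long} maintains a set $S=X\cap\Omega$, where $\Omega$ is an intersection of slabs. It uses the following step.

\medskip\noindent\textsc{Check}. Compute an orthonormal eigenbasis of $\Sigma_S$. Guess either one of the eigenvectors or the answer ``none''. If an eigenvector $v$ is guessed, the round ends with output $\psi(x)=v(x)^2\one[x\in\Omega]/(2d)$. Otherwise let $U$ be the span of the eigenvectors with eigenvalue at least $1/2$, and abort if $\operatorname{codim}U>k$.

\begin{algorithm}[ht]
\caption{Long round}\label{alg:long}
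\KwIn{A multiset $X$, a cone $\V$, and an integer $B$}
Draw $G$ as in Lemma~\ref{lem:width}, and set $S\leftarrow X$\;
\For{at most $N$ epochs}{
\textsc{Check}\;
Guess $y$ from the list of Lemma~\ref{lem:jump}\;
Guess whether to stop. If so, find $\varphi\in\V$ that is negative on $S^-(y)$ and \Return $\varphi$\;
$S\leftarrow\{x\in S:|y(x)|\le L+1\}$\;
\textsc{Check}\;
Guess $\varphi$ from the list of Lemma~\ref{lem:refine}\;
Guess whether to stop. If so, \Return $\varphi$\;
$S\leftarrow\{x\in S:|\varphi(x)|<1/(2\Lambda)\}$\;
}
\end{algorithm}

Any step that cannot be carried out aborts the trial.

\begin{proposition}[Long Round]\label{prop:long}
Let $X$ be $(1/d)$-isotropic with $m\ge d/\eps$ points, and let $\theta\in\V$ satisfy \eqref{eq:Z}. Suppose that $2\Lambda\|\theta\|\le2^B|\theta(x)|$ for every $x\in X$ with $\theta(x)\ne0$. Algorithm~\ref{alg:long} runs in time $m^{O(k+\ell)}\poly(B,\text{input length})$. With probability at least $m^{-O(N(k+\ell))}$ it outputs one of the following.
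\begin{enumerate}[label=\textnormal{(\alph*)},nosep]
\item A vector $\varphi\in\V$ that is negative on at least a $\rho\zeta$ fraction of $X$.
\item A function $\psi\in\Psi$ with $\E_Z[\psi]\ge\E[\psi]+\tau/(8d)$.
\end{enumerate}
\end{proposition}

Call a unit eigenvector $v$ of $\Sigma_S$ \emph{profitable} if
\[
\E_Z[v(x)^2\one_S]\ge\E[v(x)^2\one_S]+\tau/4 .
\]
Guessing a profitable eigenvector in \textsc{Check} gives outcome (b). The next lemma shows that when there is none, little can have been removed.

\begin{lemma}\label{lem:account}
Suppose that $|Z\setminus S|\le2d^{-4}|Z|$ and that the eigenbasis of $\Sigma_S$ contains no profitable vector.
\begin{enumerate}[label=\textnormal{(\roman*)},nosep]
\item At most $k$ eigenvalues of $\Sigma_S$ are smaller than $1/2$.
\item If $X\setminus S$ contains disjoint sets $R_1,\dots,R_t$ with $\|\Sigma_{R_i}\|>\tau$ for all $i$, then $t\le4\Gamma^2/\tau^2$.
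\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_j$ be the eigenvectors and $1-\alpha_j$ the eigenvalues, and put $\Delta=\E[xx^\top]-\E_Z[xx^\top]$. Since $v_j$ is not profitable,
\[
\E_Z[v_j(x)^2]\le\E_Z[v_j(x)^2\one_S]+2d\cdot2d^{-4}\le1-\alpha_j+\tau/4+4d^{-3}.
\]
Also $\E[v_j(x)^2]\ge1-1/d$. Since $1/d$ is much smaller than $\tau$, we get $v_j^\top\Delta v_j\ge\alpha_j-\tau/3$. Balance now gives
\begin{equation}\label{eq:frob}
\sum_j(\alpha_j-\tau/3)_+^2\le\|\Delta\|_F^2\le\Gamma^2 .
\end{equation}
Part (i) follows because $(1/2-\tau/3)^2\ge1/5$.

For (ii), choose unit vectors $u_i$ with $u_i^\top\Sigma_{R_i}u_i>\tau$. Let $\Pi$ be the orthogonal projection onto their span, which has dimension $t'\le t$. We have $I-\Sigma_S\succeq\sum_i\Sigma_{R_i}-I/d$, and $\tr(\Pi\Sigma_{R_i})>\tau$ for each $i$. So $\tr(\Pi(I-\Sigma_S))\ge t\tau-t/d$. The $t'$ largest $\alpha_j$ therefore sum to at least $t\tau-t/d$, and the corresponding terms $(\alpha_j-\tau/3)_+$ sum to at least $t\tau/2$. By Cauchy--Schwarz and \eqref{eq:frob}, $t\tau^2/4\le\Gamma^2$.
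\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:long}]
Assume that $G$ is good. We describe a sequence of guesses that leads to (a) or (b). Each epoch has $m^{O(k+\ell)}$ possible guesses, so the probability bound follows. Replacing $\theta$ by a positive multiple changes neither $Z$ nor the hypotheses. We use this freely in the analysis, and the algorithm never needs to know the multiple.

We maintain two invariants.
\begin{enumerate}[label=(I\arabic*),nosep]
\item Each of the two deletions in an epoch removes at most $d^{-5}|Z|$ points of $Z$.
\item The set $R$ removed during a completed epoch has $\|\Sigma_R\|>\tau$.
\end{enumerate}
Since $N\le d$, (I1) implies that $|Z\setminus S|\le2d^{-4}|Z|$ at all times. In each \textsc{Check} we guess a profitable eigenvector if there is one, which gives (b). Otherwise we guess ``none'', and Lemma~\ref{lem:account}(i) shows that $U$ satisfies \eqref{eq:U}.

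\medskip\noindent\emph{The jump.}
Consider an epoch after its first \textsc{Check}. Suppose first that $\{x\in S:\theta(x)\ne0\}$ is light. Scale $\theta$ so that the smallest nonzero value of $|\theta|$ on $S$ is $2\Lambda$. Then $\|\theta\|\le2^B$, and Lemma~\ref{lem:jump} provides a vector $y$ with $S^-(y)=Z\cap S$. We guess this $y$ and stop. The linear program is feasible because $\theta$ solves it, and we obtain (a).

Otherwise, let $\lambda>0$ be the largest value of $|\theta|$ on $S$ for which
\[
R_0=\{x\in S:|\theta(x)|\ge\lambda\}
\]
is not light. Then $\|\Sigma_{R_0}\|>\tau$, while $\{x\in S:|\theta(x)|>\lambda\}$ is light. Scale $\theta$ so that $\lambda=1$, which ensures $\|\theta\|\le2^B$. Guess the vector $y$ provided by Lemma~\ref{lem:jump}. Then $S^-(y)\subseteq Z$ and $S^+(y)\cap Z=\emptyset$. If $|S^-(y)|>d^{-5}|Z|$, we stop and obtain (a). If not, the first deletion respects (I1), and afterwards $|\theta|\le\Lambda$ on $S$.

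\medskip\noindent\emph{The refinement.}
Divide $\theta$ by $\Lambda$, so that $|\theta|\le1$ on $S$ and $|\theta|\ge1/\Lambda$ on $R_0$. After the second \textsc{Check}, all hypotheses of Lemma~\ref{lem:refine} hold. Guess the vector $\varphi$ that it provides. In case (a) of that lemma we stop and obtain (a).

In case (b) we have $|\varphi-\theta|\le4d\zeta\le1/(4\Lambda)$ on $S$. So the second deletion removes every remaining point of $R_0$, which gives (I2). It removes only points with $|\theta|\ge1/(4\Lambda)$. By Markov's inequality these form at most a $32\Lambda\zeta\le d^{-5}$ fraction of $Z$, which gives (I1).

\medskip\noindent\emph{Termination.}
If epoch $N$ begins, then $N-1>4\Gamma^2/\tau^2$ epochs have been completed. By (I2) and Lemma~\ref{lem:account}(ii), its first \textsc{Check} has a profitable eigenvector. Each epoch adds at most four halfspaces to $\Omega$, so the output belongs to $\Psi$.
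\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:final}

Let $w^*$ be a valid vector that cuts at least $\eps|Q|$ points. By linear programming we may take $w^*$ to have polynomial bit length. In each multiset that arises, $Z$ denotes the points cut by $w^*$, or their images. Put
\[
T_1=\Bigl\lceil\frac{4000\,d\ln d\,\ln(1/\eps)}{\Gamma}\Bigr\rceil,\qquad
T_2=\Bigl\lceil\frac{20\ln(1/\eps)}{\tau}\Bigr\rceil+1,\qquad
K_0=\lceil C_0\,d^{10/11}\log^3(d/\eps)\rceil,
\]
where $C_0$ is a large absolute constant. Consider a round at whose start $Z$ has density $\rho'\ge\eps$ in $Q'$.

\paragraph{Choosing a piece.}
Apply Fact~\ref{fact:forster} with $\alpha=1/(4d)$, remove the points in the returned subspace, and repeat, for $J=\lceil d\ln(d^3/\eps)\rceil$ steps or until no points remain. At most an $\eps d^{-3}$ fraction of $Q'$ is left over. The pieces of size less than $\eps d^{-3}|Q'|/J$ make up at most another $\eps d^{-3}$ fraction. So some piece has size at least $\eps d^{-3}|Q'|/J$ and density
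\[
\bar\rho\ge(1-2d^{-3})\rho'\ge\eps/2 .
\]
We guess this piece. Let $V$ be its subspace and $A:V\to\R^n$ its map. Represent each point $q$ of the piece by $x=c_qAq$, where $c_q>0$ is a rational approximation of $\sqrt n/\|Aq\|$. The resulting multiset $\bar X$ is $(1/(2d))$-isotropic.

Let $\mathcal T:\R^d\to\R^n$ be the linear map determined by $(\mathcal Tw)\cdot Aq=w\cdot q$ for $q\in V$. Let $\V$ be the image under $\mathcal T$ of the cone of valid vectors, and put $\theta=\mathcal Tw^*$. The function $\mathcal Tw$ is negative at $x$ exactly when $w$ cuts $q$. Linear programs over $\V$ are solved in the variable $w$, so each solution comes with a valid preimage. All of these data have bit length polynomial in the input length and $2^{K_0}$. Hence a known $B$ of this size satisfies the hypothesis of Proposition~\ref{prop:long}.

\paragraph{Short rounds.}
If $Z$ is not $(\Gamma/2)$-balanced in $\bar X$, we guess a short round. Weighting by $\psi$ changes the density from $\bar\rho$ to $\bar\rho\,\E_Z[\psi]/\E[\psi]$. By Lemma~\ref{lem:short}, with constant probability this is at least $\bar\rho(1+\Gamma/(1500\,d\ln d))$, and $\E[\psi]\ge1/3$.

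\paragraph{Long rounds.}
Otherwise we guess a long round. Let $\xi=(\eps/d)^{10}$. The subgraph of a function in $\Psi$ is a fixed Boolean combination of one quadric and $O(N)$ halfspaces, so these subgraphs have VC dimension $\poly(d)$. By Fact~\ref{fact:vc} and Hoeffding's inequality, there is an $m=\poly(d/\eps)$ for which the following holds with probability at least $1/2$. The averages over the sample $X$ and over $\bar X$ differ by at most $\xi$ for all of these functions:
\begin{itemize}[nosep]
\item $\psi$ and $\psi\one_Z$, for all $\psi\in\Psi$;
\item the indicators of all halfspaces, including $\one_Z$;
\item all coordinates of $x$, $xx^\top$, $x\one_Z$ and $xx^\top\one_Z$.
\end{itemize}
On this event $X$ is $(1/d)$-isotropic, and $Z$ is $\Gamma$-balanced in $X$ with density $\rho\ge\bar\rho-\xi\ge\eps/4$. So Proposition~\ref{prop:long} applies.

In outcome (a), the trial returns a valid vector that cuts at least a $\rho\zeta-\xi\ge\eps\zeta/8$ fraction of the piece. In outcome (b), we have $\E[\psi\one_Z]\ge\rho(\E[\psi]+\tau/(8d))$ over $X$. Passing to $\bar X$ changes the two sides by $O(\xi)$, so over $\bar X$
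\[
\E[\psi\one_Z]\ge\bar\rho\,\bigl(\E[\psi]+\tau/(9d)\bigr).
\]
Isotropy gives $\E[\psi]\le1/d$. So the weighted density is at least $\bar\rho(1+\tau/9)$. Moreover $\E[\psi]\ge\E[\psi\one_Z]\ge\eps\tau/(18d)$.

\paragraph{Size of $Q'$.}
There are at most $T_1+T_2=O(d^{10/11}\log^2(d/\eps))$ rounds. In each, choosing the piece and weighting by $\psi$ shrink $Q'$ by a factor of at most $\poly(d/\eps)$. Rounding down loses at most $|Q|$ points. For large $C_0$, induction on the number of rounds gives $|Q'|\ge2^{K_0}|Q|$ throughout. Rounding therefore lowers the density by at most $2^{-K_0}\le\eps d^{-3}$ in each round.

\paragraph{Conclusion.}
Including the losses from choosing the piece and from rounding, a short round multiplies the density of $Z$ in $Q'$ by at least $1+\Gamma/(2000\,d\ln d)$. A long round with outcome (b) multiplies it by at least $1+\tau/10$. The density starts at $\eps$ or more and never exceeds $1$. So outcome (a) occurs after at most $T_1$ short rounds and within $T_2$ long rounds.

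At that time the returned vector cuts at least $|Q'|/\poly(d/\eps)\ge2^{K_0}|Q|/\poly(d/\eps)$ points of $Q'$. Each element of $Q$ has at most $2^{2K_0}$ copies, so the vector cuts at least $2^{-O(K_0)}|Q|$ points of $Q$.

The probability that all guesses and random choices succeed is at least $2^{-\Theta}$, where
\begin{align*}
\Theta&=O\bigl((T_1+T_2)\log(d/\eps)+T_2\,N(k+\ell)\log m\bigr)\\
&=O\bigl((d/\Gamma+\Gamma^{2}\cdot\Gamma^{6}\cdot\Gamma^{2})\log^3(d/\eps)\bigr)=O(K_0).
\end{align*}
Whatever the guesses, a trial takes time $2^{O(K_0)}\poly(\text{input length})$, and any vector it returns is valid. We run $2^{O(K_0)}\log(1/\delta)$ trials and output the vector that cuts the most points of $Q$. Taking $K$ to be a large constant multiple of $K_0$ completes the proof. \qed

\end{document}
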